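\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\adj}{adj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
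\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Symmetric powers of cubic surfaces]{Stable birational types of symmetric powers of cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the stable birational relations between the symmetric powers $X^{(n)}$ of a generic cubic surface $X$ in characteristic zero, for $n$ prime to $3$. There are exactly two types, those of $X$ and of $X^{(4)}$. Thus the Cassels--Swinnerton-Dyer conjecture for cubic surfaces, which is now a theorem, does not come from a stable birational equivalence. If $X$ has a rational point, all powers with $n\ge 3$ are stably birational to each other, and we give examples over $\QQ$ in which they are not stably birational to $X$. In these examples rational points do not generate the Chow group of zero-cycles. The obstruction is a Brauer class attached to a Hermitian determinantal representation.
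\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem in the arithmetic of a variety $X$ is to compare its closed points with its rational points. Cassels and Swinnerton-Dyer conjectured that a cubic hypersurface with a closed point of degree prime to $3$ has a rational point. For cubic surfaces this was proved in three steps. Coray \cite{Coray} reduced the degree of the point to $1$, $4$ or $10$, Voisin \cite{Voisin} removed degree $10$, and Alexeev and Schreieder \cite{AS} recently settled degree $4$.

Effective zero-cycles of degree $n$ are parametrised by the symmetric power $X^{(n)}$, and a statement of this kind is best explained by a stable birational equivalence between symmetric powers. For instance, if $X$ is a cubic surface, the third point on a secant line gives a birational map
\begin{equation}\label{eq:secant}
X^{(2)}\dashrightarrow X\times \PP^2.
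\end{equation}
Koll\'ar \cite{Kollar-SB} found such equivalences for Severi--Brauer varieties. Porzio \cite{Porzio} proved that the symmetric powers of a geometrically rational surface fall into finitely many stable birational types. For cubic surfaces, Galkin and Popov \cite{GP} showed that $X^{(4)}\times X$ is stably birational to $X^{(3)}\times X$. Applied over the function field of $X^{(n)}$, the theorem of \cite{AS} produces a rational map $X^{(n)}\dashrightarrow X$ for every $n$ prime to $3$. These results leave open the following geometric form of the conjecture.

\begin{question}\label{q:main}
Let $X$ be a smooth cubic surface and let $n$ be prime to $3$. Is $X^{(n)}$ stably birational to $X$? Is every zero-cycle of degree one on $X$ rationally equivalent to a rational point?
\end{question}

In this paper we answer both parts in the negative, and we find the statements that hold instead. The base field $\kk$ always has characteristic zero, and $V\sim V'$ means that $V$ and $V'$ are stably birational over $\kk$.

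\subsection{Symmetric powers of cubic surfaces}

We first show that the reductions of Coray and Voisin can be realised by stable birational equivalences.

\begin{theorem}[see Theorems \ref{thm:prime-to-3} and \ref{thm:pointed}]\label{thm:intro-positive}
Let $X$ be a smooth cubic surface over $\kk$.
\begin{enumerate}
\item We have $X^{(n)}\sim X^{(4)}$ for all $n\ge 4$ prime to $3$.
\item If $X(\kk)\ne\emptyset$, then $X^{(n)}\sim X^{(3)}$ for all $n\ge 3$.
\end{enumerate}
\end{theorem}

Our main result says that the last reduction, from degree $4$ to degree $1$, cannot be realised in this way. By the \emph{generic cubic surface} over $\kk$ we mean the surface over $\kk(a_1,\dots,a_{20})$ defined by the cubic form with coefficients $a_i$.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:intro-main}
The generic cubic surface $X$ over $\kk$ is not stably birational to $X^{(n)}$ for any $n\ge 3$. If $\kk$ is finitely generated or $p$-adic, the same holds for some smooth cubic surface over $\kk$ with a rational point.
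\end{theorem}

Together with \eqref{eq:secant}, the two theorems show that the powers $X^{(n)}$ of the generic cubic surface with $3\nmid n$ have exactly two stable birational types. For the surfaces with a rational point in Theorem \ref{thm:intro-main}, this holds for the powers with all $n\ge 1$.

The proof of Theorem \ref{thm:intro-main} takes place over a $p$-adic field, where the number of Brauer equivalence classes of rational points is a stable birational invariant. We take $X=\{\det M=0\}$ for a Hermitian $3\times 3$ matrix $M$ of linear forms. The discriminant of the rank two Hermitian form $M(x)$ defines a Brauer class on $X$, and this class can be nonzero at $x$ only if the reduction of $M(x)$ has rank at most one. We arrange that the rank drops at a point of degree $3$ over the residue field, but at no rational point. Cycles of degree $3$ then reach a value of the Brauer class which rational points miss.

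\subsection{Applications to zero-cycles}

Let $X$ be a smooth cubic surface with a rational point. Colliot-Th\'el\`ene \cite{CT} proved that $\CH_0(X)$ is generated by closed points of degrees $1$ and $3$, and that every class of degree at least $10$ is effective; see \cite{Voisin} for further effectivity bounds. The points of degree $3$ turn out to be necessary, and this gives the optimal bound.

\begin{theorem}[see Theorems \ref{thm:pointed} and \ref{thm:chow}]\label{thm:intro-chow}
On a smooth cubic surface with a rational point, every zero-cycle of degree at least $3$ is rationally equivalent to an effective one. Over every finitely generated or $p$-adic field there is such a surface for which $\CH_0(X)$ is not generated by points of degree at most $2$. On this surface there are non-effective classes of degrees $1$ and $2$.
\end{theorem}

The first assertion needs only a short addition to the argument of \cite{CT}. The main point is the counterexample, which can be made explicit.

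\begin{example}[see Example \ref{ex:explicit}]
Let $L=\QQ(\zeta_7+\zeta_7^{-1})$. The cubic surface over $\QQ$ given by
\begin{equation}\label{eq:example}
55\Nm_{L/\QQ}(\xi)-9\Tr_{L/\QQ}(\xi^3)=7w^2\Tr_{L/\QQ}(\xi),\qquad (\xi,w)\in L\oplus\QQ,
\end{equation}
is smooth and has a rational point. It has a closed point with residue field $L$ whose class is not an integral combination of rational points, and it is not stably birational to its $n$-th symmetric power for any $n\ge 3$.
\end{example}

Finally, we point out a case that we do not settle. If $X$ has no rational point, we do not classify the powers $X^{(n)}$ with $3\mid n$. In particular, we do not know whether $X^{(6)}\sim X^{(3)}$ for the generic cubic surface.

\section{Preliminaries}

Varieties are geometrically integral. A \emph{$p$-adic field} is a finite extension of $\QQ_p$. Throughout, $X\subset\PP^3$ is a smooth cubic surface and $H=-K_X$ is its hyperplane class.

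\subsection{Symmetric powers and zero-cycles}

The Hilbert scheme $X^{[n]}$ is a smooth projective variety birational to $X^{(n)}$ \cite{Fogarty}. It is geometrically rational, as are all symmetric powers of a rational variety \cite{Mattuck}. Every effective zero-cycle of degree $n$ is the cycle of a $\kk$-point of $X^{[n]}$. We call a class in $\CH_0(X)$ \emph{effective} if it contains an effective cycle.

\begin{lemma}\label{lem:specialisation}
Let $B$ be a smooth variety, $b\in B(\kk)$ and $z\in \CH^2(X\times B)$. If the restriction of $z$ to $X_{\kk(B)}$ is effective, then so is its restriction to $X\times\{b\}$.
\end{lemma}
\begin{proof}
A regular system of parameters at $b$ gives a chain of discrete valuation rings leading from $\kk(B)$ to $\kk$. The corresponding specialisation maps \cite[\S 20.3]{Fulton} take the first restriction to the second. Each of them sends a closed point to the special fibre of its closure, so it preserves effectivity.
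\end{proof}

\subsection{Linear systems on cubic surfaces}

For $d\ge 1$ put $g_d=3d(d-1)/2+1$. This is the genus of a smooth curve in $|dH|$, and
\[
h^0(X,\cO(d))=g_d+3d=g_{d+1}.
\]
In particular $g_2=4$, $g_3=10$ and $g_4=19$.

\begin{definition}
A \emph{system of type $(g,r,\delta)$} on $X$ is a linear system $\Lambda$ over $\kk$ on a smooth blow-up $Y$ of $X$ such that
\begin{enumerate}[label=(\alph*)]
\item the general member of $\Lambda$ is a smooth geometrically connected curve of genus $g$,
\item $\dim\Lambda\ge r$,
\item the generic member of $\Lambda$, which is a curve over $\kk(\Lambda)$, has a divisor of degree $\delta$.
\end{enumerate}
\end{definition}

By Bertini's theorem, the general member of a big base-point-free complete linear system is smooth and geometrically connected.

\begin{lemma}\label{lem:systems}
On $X$ there are systems of the following types:
\begin{enumerate}
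\item $(g_d,\ g_d+3d-1,\ 3d)$ for $d\ge 1$,
\item $(g_d,\ g_d+3d-4,\ 3)$ for $d\ge 2$,
\item $(g_d-3,\ g_d+3d-10,\ 6)$ for $d\ge 3$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) take $|dH|$, and restrict $H$ to get the divisor. Next, let $A$ be a transversal intersection of $X$ with a line over $\kk$, and let $Y$ be the blow-up of $A$, with exceptional divisor $E$. The planes through the line show that $H-E$ is base-point-free. Hence
\[
dH-E=(d-1)H+(H-E),\qquad dH-2E=(d-2)H+2(H-E)
\]
are big and base-point-free in the stated ranges. Their genera are $g_d$ and $g_d-3$ by adjunction, and their intersection numbers with $E$ are $3$ and $6$. Passing through $A$ imposes at most $3$ conditions, and being singular along $A$ at most $9$. This gives (2) and (3).
\end{proof}

If $X(\kk)\ne\emptyset$, then $X$ is unirational \cite{Kollar-cubic}, so $X(\kk)$ is Zariski dense.

\begin{lemma}\label{lem:systems-pointed}
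Assume that $X(\kk)\neq\emptyset$. Let $(d,s)$ be $(2,1)$, or $(d,0)$ with $d\ge 2$, or $(d,2)$ with $d\ge 3$. For every $\kk$-point $q$ in a suitable dense open subset of $X$, there is a system of type
\[
(g_d-s,\ g_d+3d-3s-2,\ 1)
\]
all of whose members pass through $q$.
\end{lemma}
\begin{proof}
Blowing up $s$ general $\kk$-points of $X$ gives a del Pezzo surface $Y$ of degree $3-s$, with exceptional divisor $E$. The class
\[
D=dH-2E=-2K_Y+(d-2)H
\]
is big and base-point-free, because $-2K_Y$ is. It has genus $g_d-s$, and $\dim|D|\ge g_d+3d-1-3s$. The smooth members of $|D|$ cover a dense open subset of $Y\setminus E$. For $q$ in this subset we take the members through $q$. The point $q$ is a divisor of degree one on the generic member.
\end{proof}

\subsection{Brauer equivalence over $p$-adic fields}

We refer to \cite{CTS} for the standard facts about Brauer groups used here. Let $F$ be a $p$-adic field and $V$ a smooth projective geometrically rational variety over $F$. A class $\alpha\in\Br(V)$ defines a homomorphism
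\begin{equation}\label{eq:pairing}
\langle\alpha,-\rangle\colon \CH_0(V)\to\QQ/\ZZ,\qquad
P\mapsto \inv_F\cores_{F(P)/F}\alpha(P)=\inv_{F(P)}\alpha(P),
\end{equation}
which is locally constant on $V(F)$. Two points of $V(F)$ are \emph{Brauer equivalent} if every $\alpha$ takes the same value on them. Since $\Br(V)$ is finite modulo constant classes, there are finitely many Brauer equivalence classes, and they are open. We denote their number by $\beta(V)$.

\begin{lemma}\label{lem:beta}
If $V\sim V'$, then $\beta(V)=\beta(V')$.
\end{lemma}
\begin{proof}
We have $\Br(V\times\PP^m)=\Br(V)$, so $\beta(V\times\PP^m)=\beta(V)$. We may therefore assume that $V$ and $V'$ share a dense open subset $U$. Then $\Br(V)=\Br(V')$ inside $\Br(U)$. The set $U(F)$ is dense in both $V(F)$ and $V'(F)$, so it meets all Brauer equivalence classes of both varieties.
\end{proof}

\section{Equivalences between symmetric powers}

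\subsection{Moving cycles along curves}

The next proposition is a form of Coray's method \cite{Coray}. The use of specialisation in part (2) follows \cite{CT}, and we refer to \cite{Porzio} for arguments of this kind on other surfaces.

\begin{proposition}\label{prop:moving}
Assume that $X$ has a system $\Lambda$ of type $(g,r,\delta)$, and let $g\le m,n\le r$.
\begin{enumerate}
\item If $m\equiv\pm n \pmod\delta$, then $X^{(m)}\sim X^{(n)}$.
\item If all members of $\Lambda$ pass through a $\kk$-point $q$, then for every effective zero-cycle $z$ of degree $n$ on $X$ the class of $z+(m-n)q$ is effective.
\end{enumerate}
\end{proposition}
\begin{proof}
We may assume that $r=\dim\Lambda$. The incidence scheme
\[
\{(C,Z)\in\Lambda\times Y^{[n]}\mid Z\subset C\}
\]
has two irreducible open subsets. The first, $I_1$, is given by the condition that $C$ is smooth and geometrically connected. Its generic fibre over $\Lambda$ is $\Gamma^{(n)}$, where $\Gamma$ is the generic member. The second, $I_2$, is given by the condition that $Z$ imposes independent conditions on $\Lambda$. It is the projectivisation of a vector bundle over an open subset of $Y^{[n]}$. On a smooth connected member $C$ the system $\Lambda$ cuts out a vector space of sections of dimension $r\ge n$, so $n$ general points of $C$ impose independent conditions. Thus $I_1\cap I_2\ne\emptyset$, and the function field of $\Gamma^{(n)}$ is purely transcendental over $\kk(X^{(n)})$. The same holds for $m$.

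(1) Choose a divisor $G$ on $\Gamma$ such that $D\mapsto G\pm D$ takes degree $n$ to degree $m$. This map identifies $\Pic^n_\Gamma$ with $\Pic^m_\Gamma$. As $m,n\ge g$, the generic fibres of $\Gamma^{(n)}\to\Pic^n_\Gamma$ and $\Gamma^{(m)}\to\Pic^m_\Gamma$ are Severi--Brauer varieties $B_n$ and $B_m$ over the same field. Over the function field of $B_n$ we have the tautological divisor $D$, and $B_m$ becomes the projective space $|G\pm D|$. Symmetrically, $B_n$ splits over the function field of $B_m$. Hence $B_n\times B_m$ is rational over each factor, and (1) follows.

(2) Since $I_1\cap I_2\ne\emptyset$, the generic cycle $Z$ of degree $n$ lies on a smooth geometrically connected member $C$ defined over $\kk(X^{[n]})$. The divisor $Z+(m-n)q$ on $C$ has degree $m\ge g$, so its class is effective by Riemann--Roch. We push it forward to $X$ and apply Lemma~\ref{lem:specialisation} with $B=X^{[n]}$.
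\end{proof}

\begin{example}\label{ex:line}
If $X$ contains a curve of degree prime to $3$ defined over $\kk$, for instance a line, then $|H|$ has type $(1,3,1)$. Hence $X^{(3)}\sim X$.
\end{example}

\subsection{Arbitrary cubic surfaces}

Lemma \ref{lem:systems} does not connect degree $10$ to any smaller degree. To cross this gap we use vector bundles of rank two, an idea due to Voisin \cite{Voisin}.

\begin{proposition}\label{prop:11-8}
The varieties $X^{(11)}\times\PP^2$ and $X^{(8)}\times\PP^8$ are birational.
\end{proposition}

The proof is given in Appendix \ref{app:bundles}.

\begin{theorem}\label{thm:prime-to-3}
For every smooth cubic surface $X$ and every $n\ge 4$ prime to $3$ we have $X^{(n)}\sim X^{(4)}$.
\end{theorem}
\begin{proof}
Write $m\sim n$ for $X^{(m)}\sim X^{(n)}$. For $d\ge 2$ let $J_d$ be the set of integers prime to $3$ in the interval $[g_d,g_d+3d-1]$. These sets partition the integers $n\ge4$ prime to $3$. We apply Proposition \ref{prop:moving}(1) to the systems of Lemma \ref{lem:systems}.

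First we show that $n\sim g_d$ for all $n\in J_d$. If $n\le g_d+3d-4$, this follows from system (2). Since $g_d\equiv 1\pmod 3$, the remaining elements of $J_d$ are $g_d+3d-3$ and $g_d+3d-2$. For them system (1) gives $n\sim 3d^2-n$. As $3d^2=2g_d+3d-2$, the number $3d^2-n$ is $g_d+1$ or $g_d$, and both have been treated.

Now let $d\ge 4$. Then $g_d-2$ and $g_d$ lie in $[g_d-3,g_d+3d-10]$, and their sum $3d(d-1)$ is divisible by $6$. So system (3) gives $g_d\sim g_d-2$, which connects $J_d$ to $J_{d-1}$. Finally, Proposition \ref{prop:11-8} connects $11\in J_3$ to $8\in J_2$, and $g_2=4$.
\end{proof}

\subsection{Cubic surfaces with a rational point}

\begin{theorem}\label{thm:pointed}
Let $X$ be a smooth cubic surface with $X(\kk)\ne\emptyset$. Then $X^{(n)}\sim X^{(3)}$ for all $n\ge 3$, and every class of degree at least $3$ in $\CH_0(X)$ is effective.
\end{theorem}
\begin{proof}
For the systems of Lemma \ref{lem:systems-pointed} the intervals $[g,r]$ are
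\[
[3,5],\qquad [g_d,\ g_{d+1}-2]\ \text{ for } d\ge 2,\qquad [g_d-2,\ g_d+3d-8]\ \text{ for } d\ge 3.
\]
They form a chain $[3,5],[4,8],[8,11],[10,17],[17,23],\dots$ in which consecutive intervals meet. The first claim follows from Proposition \ref{prop:moving}(1).

Let $z$ be a zero-cycle of degree at least $3$. Choose $N\ge 6$ which bounds the degrees of the closed points in the support of $z$. Finitely many of the intervals cover $[3,N]$, and we choose one point $q$ that serves for all of them. Let $\Eff_n\subset\CH_0(X)$ be the set of effective classes of degree $n$. By Proposition \ref{prop:moving}(2), the set
\[
\Sigma=\Eff_n-\,nq
\]
is the same for all $3\le n\le N$. It contains $0$, and comparing $n=3$ with $n=6$ shows that it is closed under addition. Classes of degree zero are torsion, because $X$ is geometrically rational. Therefore $\Sigma$ is a group. It contains $P-\deg(P)q$ for every closed point $P$ of degree at most $N$, so it contains $z-\deg(z)q$. Thus $z\in \Eff_3+(\deg z-3)q$.
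\end{proof}

Applying the theorem over $\kk(X)$, we extend the result of \cite{GP} to all $n$.

\begin{corollary}
For every smooth cubic surface $X$ and every $n\ge 3$ we have $X^{(n)}\times X\sim X^{(3)}\times X$.
\end{corollary}

\section{Hermitian cubic surfaces}

\subsection{The Brauer class}

Let $K=\kk(\sqrt a)$ be a quadratic field extension, and write $v^*$ for the conjugate transpose of a matrix $v$. Let
\[
M(x)=x_0M_0+x_1M_1+x_2M_2+x_3M_3,
\]
where the $M_i$ are Hermitian $3\times 3$ matrices over $K$. Then $\det M$ is a cubic form over $\kk$. We assume that it defines a smooth surface, which we denote by $X_M$. The adjugate matrix $\adj M$ is Hermitian, so for each $v\in K^3$ we get a quadratic form over $\kk$:
\[
f_v=v^*(\adj M)\,v.
\]

\begin{lemma}\label{lem:class}
Let $\ell$ be a nonzero linear form, and let $v$ be such that $f_v\neq 0$. The class of the quaternion algebra $(a,f_v/\ell^2)$ over $\kk(X_M)$ does not depend on $v$ and $\ell$, and it comes from a class $\alpha_M\in\Br(X_M)$.
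\end{lemma}
\begin{proof}
On $X_M$ the matrix $\adj M$ has rank at most one, which gives
\[
f_uf_v=\Nm_{K/\kk}\bigl(u^*(\adj M)\,v\bigr).
\]
This proves the independence. We have $\partial(\det M)/\partial x_i=\operatorname{tr}\bigl((\adj M)M_i\bigr)$, so by smoothness $\adj M$ vanishes nowhere on $X_M$. By polarisation, the forms $f_v$ have no common zero on $X_M$. Thus near any point we can choose $v$ and $\ell$ such that $f_v/\ell^2$ is a unit. The class is therefore unramified.
\end{proof}

\begin{remark}
Brauer classes of order two on cubic surfaces were described by Swinnerton-Dyer \cite{SD} in terms of Galois-invariant double-sixes. Here the double-six is the one given by the determinantal representations $M$ and $M^{T}$. We will only use the formula in Lemma \ref{lem:class}.
\end{remark}

Now let $F$ be a $p$-adic field with residue field $\FF_q$, and let $F_2$ and $F_3$ be its unramified extensions of degrees $2$ and $3$. We take $\kk=F$ and $K=F_2$, and we assume that the $M_i$ have integral entries. For a point $x\in X_M(F_3)$, choose integral coordinates one of which is a unit, and let $\mu(x)$ be the least valuation of a $2\times 2$ minor of $M(x)$.

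\begin{lemma}\label{lem:evaluation}
Let $F'$ be $F$ or $F_3$, and let $x\in X_M(F')$. Then $\inv_{F'}\alpha_M(x)=\mu(x)/2$ in $\QQ/\ZZ$.
\end{lemma}
\begin{proof}
Let $\pi\in F$ be a uniformiser. The Hermitian matrix $\pi^{-\mu(x)}\adj M(x)$ is integral and has nonzero reduction. Since the trace form of $\FF_{q^2}/\FF_q$ is non-degenerate, polarisation gives an integral vector $v\in F_2^3$ such that $f_v(x)$ has valuation $\mu(x)$. Take for $\ell$ a coordinate which is a unit at $x$. The extension $F'(\sqrt a)/F'$ is unramified of degree two, so the invariant of $(a,f_v(x))$ is $\mu(x)/2$.
\end{proof}

\subsection{Special matrices}

\begin{definition}\label{def:special}
An integral Hermitian matrix $M$ of linear forms over $F_2$ is \emph{special} if
\begin{enumerate}[label=(\alph*)]
\item $X_M$ is smooth and $X_M(F)\ne\emptyset$,
\item the reduction of $M$ has rank at least two at every point of $\PP^3(\FF_q)$,
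\item there is a point $P\in X_M(F_3)$ with $\mu(P)=1$.
\end{enumerate}
\end{definition}

Condition (b) says in particular that $\mu=0$ on $X_M(F)$, so $P$ defines a closed point of degree $3$. By Lemma \ref{lem:evaluation} and \eqref{eq:pairing}, a special matrix satisfies
\begin{equation}\label{eq:values}
\langle\alpha_M,x\rangle=0\quad\text{for all } x\in X_M(F),\qquad \langle\alpha_M,P\rangle=\tfrac12.
\end{equation}

\begin{example}\label{ex:explicit}
Let $L=\QQ(\zeta_7+\zeta_7^{-1})$ and $K=\QQ(i)$. The prime $3$ is inert in both fields. Let $\sigma$ generate the Galois group of $L$. On the vector space $L\oplus\QQ\ni(\xi,w)$ we use the coordinates $w$ and $\xi_j=\sigma^j(\xi)$, $j\in\ZZ/3$, which are defined over $L$. Put
\[
M'=\begin{pmatrix}
\xi_0 & 3\xi_2+iw & 3\xi_1-iw\\
3\xi_2-iw & \xi_1 & 3\xi_0+iw\\
3\xi_1+iw & 3\xi_0-iw & \xi_2
\end{pmatrix}.
\]
Let $e_0,e_1,e_2$ be an integral basis of $L$, and let $\Omega=(\sigma^j e_l)_{j,l}$, so that $\det\Omega=\pm7$. The automorphism $\sigma$ cyclically permutes the rows of $\Omega$, and both the rows and the columns of $M'$. Hence $M=\Omega^TM'\Omega$ is a Hermitian matrix of linear forms over $\ZZ[i]$. We check that it is special over $\QQ_3$. As $\Omega$ is invertible at $3$, we may compute with $M'$ and with the coordinates $\xi_j$.

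(a) We have $\det M'=f-7w^2\ell$, where
\[
f=55\xi_0\xi_1\xi_2-9(\xi_0^3+\xi_1^3+\xi_2^3),\qquad \ell=\xi_0+\xi_1+\xi_2.
\]
So $X_M$ is the surface \eqref{eq:example}. The Hesse cubic $f=0$ is smooth since $(55/9)^3\ne 27$. It meets the line $\ell=0$ transversally, because $f=28\xi_0\xi_1\xi_2$ on this line. A singular point of $X_M$ would satisfy $w\ell=0$, and these two facts exclude the cases $w=0$ and $w\neq 0$ respectively. The point $\xi=0$, $w=1$ is rational.

(b) Let $(\xi,w)\in\FF_{27}\oplus\FF_3$ be nonzero. If $w=0$, the reduction of $M'$ is diagonal of rank three. A matrix $(m_{jl})$ of rank at most one satisfies $m_{01}m_{12}m_{20}=m_{10}m_{21}m_{02}$. For the reduction of $M'$ this reads $(iw)^3=(-iw)^3$, which fails if $w\ne 0$.

(c) At the $L$-point $P$ with $(\xi_0:\xi_1:\xi_2:w)=(1:3:3:0)$ we have
\[
M'(P)=\begin{pmatrix}1&9&9\\9&3&3\\9&3&3\end{pmatrix}.
\]
This matrix is singular, it has rank one modulo $3$, and it has a minor equal to $-78$. So $\mu(P)=1$.
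\end{example}

\begin{proposition}\label{prop:existence}
Let $\kk$ be a dense subfield of a $p$-adic field $F$. There are field extensions $K/\kk$ and $L/\kk$ with $K\otimes_\kk F=F_2$ and $L\otimes_\kk F=F_3$, and a Hermitian matrix $M$ of linear forms over $K$, such that $M$ is special over $F$, the surface $X_M$ has a $\kk$-point, and the point $P$ is defined over $L$.
\end{proposition}
\begin{proof}
The fields $K$ and $L$ are obtained by lifting irreducible polynomials over $\FF_q$ to $\kk$. Fix a uniformiser $\pi\in\kk$ of $F$, and a basis of $L$ which is an integral basis of $F_3/F$. For column vectors $v,v'\in (KL)^3$ and $u,u'\in K^3$ put
\[
R=vv^*+\pi v'v'^*,\qquad S=uu^*+u'u'^*,
\]
and define a Hermitian matrix of linear forms on $L\oplus\kk$ by
\[
M(\xi,w)=\Tr_{KL/K}(\xi R)+wS.
\]
The matrices $S$ and $R$ are singular. The first is the value of $M$ at the $\kk$-point $(0,1)$. The second is its value at the $L$-point $P=(e,0)$, where $e\in L\otimes_\kk L$ is the idempotent corresponding to the identity of $L$. Since $F_3/F$ is unramified, $e$ is integral with nonzero reduction.

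We take the four vectors to be integral and prescribe their reductions, denoted by bars. Let the entries of $\bar v$ form a basis of $\FF_{q^3}/\FF_q$, and let $\bar v'$ be linearly independent of $\bar v$. The matrix of $2\times 2$ minors of $R$ is $\pi(v\wedge v')(v\wedge v')^*$, so $\mu(P)=1$.

The matrices $\Tr(\xi\bar v\bar v^*)$ with $\xi\in\FF_{q^3}$ form a three-dimensional space $\Delta$ over $\FF_q$. They are the Gram matrices of the forms $(y,y')\mapsto\Tr(\xi yy')$, so all nonzero elements of $\Delta$ are invertible. There are $q^9$ Hermitian matrices over $\FF_{q^2}$, of which
\[
1+\frac{q^6-1}{q+1}<q^6
\]
have rank at most one. Hence some coset $\bar S+\Delta$ contains no matrix of rank at most one. By the Chevalley--Warning theorem, the four-dimensional space $\Delta+\FF_q\bar S$ contains a nonzero singular matrix. It does not lie in $\Delta$, so we may assume that it is $\bar S$. Then $\bar S$ has rank two. As the norm $\FF_{q^2}\to\FF_q$ is surjective, we can write $\bar S=\bar u\bar u^*+\bar u'\bar u'^*$. With these reductions, condition (b) of Definition \ref{def:special} holds.

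It remains to achieve smoothness. The quadruples $(v,v',u,u')$ are the $\kk$-points of an affine space, and those with the prescribed reductions are Zariski dense in it. So it suffices to find one smooth member over $\overline\kk$. Over $\overline\kk$, the three conjugates of $R$ and the matrix $S$ become four arbitrary $3\times 3$ matrices of rank at most two, and $M$ is their general linear combination. Every smooth cubic surface over $\overline\kk$ is determinantal \cite[Corollary 6.4]{Beauville}. Choosing coordinates in which the four coordinate points lie on such a surface, we see that it occurs in our family.
\end{proof}

\begin{lemma}\label{lem:open}
The set of cubic forms $\det M$, with $M$ special, contains a nonempty open subset of $F^{20}$.
\end{lemma}
\begin{proof}
Special matrices exist by Proposition \ref{prop:existence}. They form an open set: condition (b) depends only on the reduction, and (a) and (c) are open by the implicit function theorem. The morphism $M\mapsto\det M$ is dominant, again by \cite[Corollary 6.4]{Beauville}, so it is smooth on a dense Zariski open set. This set contains a special matrix, and near that matrix the morphism is open on $F$-points.
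\end{proof}

\section{Applications to stable birationality and zero-cycles}

\subsection{Stable birational types}

\begin{proposition}\label{prop:local}
Let $X=X_M$ for a special matrix $M$ over a $p$-adic field $F$. Then $\beta(X^{[n]})>\beta(X)$ for all $n\ge 3$. In particular, $X^{(n)}$ is not stably birational to $X$.
\end{proposition}
\begin{proof}
The universal subscheme in $X\times X^{[n]}$ is finite and flat over $X^{[n]}$. Pulling back and corestricting, we obtain from each $\alpha\in\Br(X)$ a class $\alpha^{[n]}\in\Br(X^{[n]})$. Corestriction commutes with base change, so for a reduced subscheme $Z\in X^{[n]}(F)$ with cycle $[Z]$ we have
\[
\langle\alpha^{[n]},Z\rangle=\langle\alpha,[Z]\rangle.
\]
Let $x_1,\dots,x_b$ represent the Brauer equivalence classes of $X(F)$, where $b=\beta(X)$. The set $X(F)$ is infinite, so we can choose further distinct points $y_1,\dots,y_{n-1}$ in it. The subschemes
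\[
Z_j=\{x_j,y_1,\dots,y_{n-1}\},\qquad j=1,\dots,b,
\]
are distinguished from each other by the classes $\alpha^{[n]}$. By \eqref{eq:values}, the class $\alpha_M^{[n]}$ vanishes on all of them, while it takes the value $1/2$ on
\[
Z_0=\{P,y_1,\dots,y_{n-3}\}.
\]
Thus $\beta(X^{[n]})\ge b+1$. The last claim follows from Lemma \ref{lem:beta}.
\end{proof}

\begin{theorem}\label{thm:main}
The following smooth cubic surfaces $X$ are not stably birational to $X^{(n)}$ for any $n\ge 3$:
\begin{enumerate}
\item the generic cubic surface over any field $\kk$ of characteristic zero,
\item some cubic surface with a rational point, over any given finitely generated or $p$-adic field,
\item a positive proportion of cubic surfaces over $\QQ$, ordered by the size of their coefficients.
\end{enumerate}
\end{theorem}
\begin{proof}
Stable birationality is preserved by field extensions. By Proposition \ref{prop:local}, it suffices in each case to reach a surface $X_M$, with $M$ special, by extending scalars to a $p$-adic field.

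(2) Since $\QQ_p$ has infinite transcendence degree over $\QQ$, a finitely generated field embeds in a $p$-adic field, and its closure there is again a $p$-adic field. So we can apply Proposition \ref{prop:existence}.

(1) A stable birational equivalence between $X$ and $X^{(n)}$ would be defined over $\kk_0(a_1,\dots,a_{20})$ for a finitely generated subfield $\kk_0\subset\kk$. Embed $\kk_0$ in a $p$-adic field $F$. As $\kk_0$ is countable, Baire's theorem gives a point in the open set of Lemma \ref{lem:open} whose coordinates are algebraically independent over $\kk_0$. This point defines an embedding $\kk_0(a_1,\dots,a_{20})\to F$ under which $X$ becomes $X_M$ with $M$ special.

(3) For $F=\QQ_p$, the open set of Lemma \ref{lem:open} lies in $\ZZ_p^{20}$. It therefore contains all integral cubic forms in some congruence class modulo a power of $p$.
\end{proof}

\subsection{Zero-cycles}

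\begin{theorem}\label{thm:chow}
Let $X$ be a surface over $\kk$ given by Proposition \ref{prop:existence}, or the surface \eqref{eq:example} over $\kk=\QQ$. Let $P$ be its distinguished closed point of degree $3$, and let $x\in X(\kk)$. Then $P$ does not lie in the subgroup of $\CH_0(X)$ generated by closed points of degree at most $2$. In particular, the classes $P-2x$ and $P-x$ are not effective.
\end{theorem}
\begin{proof}
Let $\theta\colon\CH_0(X)\to\QQ/\ZZ$ be the extension of scalars to $F$ followed by $\langle\alpha_M,-\rangle$. By \eqref{eq:values}, $\theta$ vanishes on rational points and $\theta(P)=1/2$. It remains to show that $\theta(Q)=0$ for every closed point $Q$ of degree $2$.

A line through two general rational points shows that the class $H^2$ is a sum of three rational points, so $\theta(H^2)=0$. If the line spanned by $Q$ is not contained in $X$, then $H^2-Q$ is the class of a rational point. If it is contained in $X$, then $Q$ is rationally equivalent to twice a rational point of this line. In both cases $\theta(Q)=0$.
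\end{proof}

\begin{remark}
The obstruction has order two, but it disappears over an extension of odd degree. Indeed, one of the $27$ lines is defined over such an extension, and over it all positive symmetric powers of $X$ are stably birational to $X$ by Example \ref{ex:line} and Theorem \ref{thm:pointed}. Thus on the surfaces of Theorem \ref{thm:main}, no invariant which is detected by extensions of odd degree can distinguish $X$ from $X^{(4)}$.
\end{remark}

\appendix

\section{Proof of Proposition \ref{prop:11-8}}\label{app:bundles}

We compare the zero loci of two sections of the same vector bundle of rank two. Conditions on subschemes are checked over an algebraic closure.

\medskip
\textbf{The bundles.} Let $W\subset X^{[11]}$ be the open set of reduced subschemes $Z$ such that no ten points of $Z$ lie on a quadric. Since $h^0(\cO_X(2))=10$, this set is nonempty, and for $Z\in W$ we have
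\[
h^0(\cI_Z(2))=0,\qquad h^1(\cI_Z(2))=1.
\]
For distinct $z,z'\in Z$, there is a quadric through the other nine points, and it misses $z$. Multiplying it by a plane which passes through $z'$ but not through $z$, we see that $Z$ imposes independent conditions on cubics. Thus $h^0(\cI_Z(3))=8$ and $h^1(\cI_Z(3))=0$.

By Serre duality, $\Ext^j(\cI_Z(3),\cO_X)$ has dimension one for $j=1$ and vanishes for the other $j$. Let
\begin{equation}\label{eq:serre}
0\to\cO_X\xrightarrow{\ s_Z\ }\cE_Z\to\cI_Z(3)\to 0
\end{equation}
be the non-split extension. Serre's construction \cite[Theorem 5.1.1]{HL} gives a locally free extension provided that every member of $|K_X+3H|=|2H|$ through ten points of $Z$ contains the eleventh. This holds vacuously, so $\cE_Z$ is a vector bundle. It has $h^0(\cE_Z)=9$ and no higher cohomology.

An automorphism of $\cE_Z$ which fixes $s_Z$ acts on $\cI_Z(3)$ by a scalar, and this scalar is $1$ because \eqref{eq:serre} does not split. As $\Hom(\cI_Z(3),\cO_X)=0$, the automorphism is the identity. So the automorphisms preserving the line spanned by $s_Z$ are scalars.

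\medskip
\textbf{An involution.} The relative $\Ext^1$ sheaf over $W$ is a line bundle which commutes with base change, so the extensions \eqref{eq:serre} fit into a family over $W$. The spaces $H^0(\cE_Z)$ form a vector bundle of rank $9$ on $W$. Let $\cP$ be its projectivisation, and let $\cP^\circ\subset\cP$ be the open set of pairs $(Z,[s])$ such that the zero scheme $Z(s)$ belongs to $W$.

For such a pair, the Koszul sequence of $s$ is a non-split extension of $\cI_{Z(s)}(3)$ by $\cO_X$. Hence there is an isomorphism $\varphi\colon\cE_Z\to\cE_{Z(s)}$ taking $[s]$ to $[s_{Z(s)}]$, and it is unique up to a scalar. The same argument applies in families. So
\[
\iota(Z,[s])=(Z(s),[\varphi(s_Z)])
\]
is an involution of $\cP^\circ$ defined over $\kk$.

\medskip
\textbf{Imposing a line section.} Let $A$ be a transversal intersection of $X$ with a line over $\kk$. The locus $W_A\subset W$ of subschemes containing $A$ is isomorphic to an open subset of $X^{[8]}$. It is nonempty, because $A$ imposes independent conditions on quadrics and the other points can be chosen general. Let $W'\subset W$ be the open set on which the restriction
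\[
H^0(\cE_Z)\to H^0(\cE_Z|_A)
\]
is surjective. We claim that a general $Z\in W_A$ lies in $W'$. The source and the target have dimensions $9$ and $6$, so we must show that the kernel has dimension at most $3$.

The map $s\mapsto s_Z\wedge s\in H^0(\cO_X(3))$ has a one-dimensional kernel. If $s$ vanishes on $A$, then $s_Z\wedge s$ vanishes to order two at the points of $A$, and it also vanishes at the eight general points of $Z\setminus A$. Let $Y$ be the blow-up of $A$, with exceptional divisor $E$, and put $D=3H-2E$. The class $D-K_Y=H+3(H-E)$ is nef and big, so Kawamata--Viehweg vanishing gives
\[
h^0(Y,D)=1+\frac{D^2-K_Y\cdot D}{2}=1+\frac{15+3}{2}=10.
\]
The eight general points cut this space down to dimension $2$, and the claim follows.

\medskip
\textbf{Conclusion.} Let $T\subset\cP^\circ$ be the preimage of $W_A$. It contains the pairs $(Z,[s_Z])$ with $Z\in W_A$, so it is a nonempty open subset of $\cP|_{W_A}$. Hence $T$ is birational to $X^{(8)}\times\PP^8$.

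The isomorphic variety $\iota(T)$ consists of the pairs $(Z,[s])\in\cP^\circ$ with $s|_A=0$. Over $W'$, the condition $s|_A=0$ defines the projectivisation of a vector bundle of rank $3$. The part of $\iota(T)$ over $W'$ is an open subset of this $\PP^2$-bundle. It is nonempty, since it contains $(Z,[s_Z])$ for $Z\in W_A\cap W'$. Therefore $\iota(T)$ is birational to $X^{(11)}\times\PP^2$. \qed

\begin{thebibliography}{CTS21}

\bibitem[AS26]{AS} V.~Alexeev and S.~Schreieder, \emph{Two proofs of the Cassels--Swinnerton-Dyer conjecture for cubic surfaces}, arXiv:2609.15930.

\bibitem[Bea00]{Beauville} A.~Beauville, \emph{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48} (2000), 39--64.

\bibitem[CT20]{CT} J.-L.~Colliot-Th\'el\`ene, \emph{Z\'ero-cycles sur les surfaces de del Pezzo (Variations sur un th\`eme de Daniel Coray)}, Enseign. Math. \textbf{66} (2020).

\bibitem[CTS21]{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

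\bibitem[Cor76]{Coray} D.~F.~Coray, \emph{Algebraic points on cubic hypersurfaces}, Acta Arith. \textbf{30} (1976), 267--296.

\bibitem[Fog68]{Fogarty} J.~Fogarty, \emph{Algebraic families on an algebraic surface}, Amer. J. Math. \textbf{90} (1968), 511--521.

\bibitem[Ful98]{Fulton} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GP18]{GP} S.~Galkin and P.~Popov, \emph{On pairs, triples and quadruples of points on a cubic surface}, preprint, 2018.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Kol02]{Kollar-cubic} J.~Koll\'ar, \emph{Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu \textbf{1} (2002), 467--476.

\bibitem[Kol18]{Kollar-SB} J.~Koll\'ar, \emph{Symmetric powers of Severi--Brauer varieties}, Ann. Fac. Sci. Toulouse Math. \textbf{27} (2018), 849--862.

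\bibitem[Mat68]{Mattuck} A.~Mattuck, \emph{The field of multisymmetric functions}, Proc. Amer. Math. Soc. \textbf{19} (1968), 764--765.

\bibitem[Por24]{Porzio} M.~Porzio, \emph{On the stable birationality of Hilbert schemes of points on surfaces}, preprint, 2024.

\bibitem[SD93]{SD} P.~Swinnerton-Dyer, \emph{The Brauer group of cubic surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{113} (1993), 449--460.

\bibitem[Voi25]{Voisin} C.~Voisin, \emph{Rank 2 vector bundles and degrees of points of del Pezzo surfaces}, preprint, 2025.

\end{thebibliography}

\end{document}
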